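\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\xk}{\mathfrak{X}_\kappa}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\plm}{\mathit{Plm}}

\begin{document}

\title{Subsymmetric sequences in Banach spaces of large density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that every Banach space of density $\kappa$ contains a
subsymmetric basic sequence if and only if $\kappa$ is an
$\omega$-Erd\H os cardinal. Thus Ketonen's upper bound of 1974 is
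exact. Counterexamples were known below the first Mahlo cardinal. For
every infinite $\kappa$ which is not $\omega$-Erd\H os, we construct
one which is uniformly convex and has an unconditional basis. This
space does not contain $\ell^2$, while each of its non trivial finite
order spreading models generates a space that does.
\end{abstract}

\maketitle

\section*{Introduction}
This paper deals with the question of how large a Banach space has to
be in order to contain a subsymmetric sequence, that is, an
unconditional basic sequence which is equivalent to all of its
subsequences. We determine the exact threshold, and we show that it is
the same for arbitrary, for reflexive and for uniformly convex spaces.

The first space without subsymmetric sequences is due to B.S.
Tsirelson \cite{T}, and a uniformly convex one was given by T. Figiel
and W.B. Johnson \cite{FJ}. In the opposite direction, J. Ketonen
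\cite{Ke} found that partition properties of the density produce such
sequences. Given a coloring $c:[\kappa]^{<\infty}\to\{0,1\}$, a set
$H\subseteq\kappa$ is \emph{homogeneous} if $c$ is constant on $[H]^m$
for each $m\in\nn$. We call the cardinal $\kappa$
\emph{$\omega$-Erd\H os} if every such coloring has an infinite
homogeneous set. Ketonen's theorem yields a subsymmetric sequence in
every Banach space whose density is $\omega$-Erd\H os.

Let $\mathfrak{ns}$ (resp. $\mathfrak{ns}_{\rm refl}$) be the least
cardinal such that every Banach space (resp. reflexive space) of at
least that density contains a subsymmetric sequence. The problem is to
compute these cardinals and, in particular, to decide whether
Ketonen's bound is exact (see \cite{DLT}, \cite{L} and \cite{BLT}).
E. Odell \cite{O} constructed a space of density $2^{\aleph_0}$
without subsymmetric sequences, and S.A. Argyros and P. Motakis
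\cite{AM} a reflexive one. J. Lopez-Abad and S. Todorcevic \cite{LT}
solved the version of the problem which concerns subsequences. They
showed that if $\kappa$ is not $\omega$-Erd\H os, then some normalized
weakly null sequence of length $\kappa$ has no subsymmetric
subsequence. For spaces, the best result known to us is due to C.
Brech, J. Lopez-Abad and S. Todorcevic \cite{BLT}. It provides
reflexive spaces without subsymmetric sequences in all densities below
the first Mahlo cardinal. The remaining gap is wide, since below the
first $\omega$-Erd\H os cardinal there are weakly compact cardinals,
and each of those is a limit of Mahlo cardinals (see \cite{Ka}). Our
main result closes it.

\begin{thm}\label{main}
For an infinite cardinal $\kappa$ the following are equivalent.
\begin{enumerate}
\item[(1)] The cardinal $\kappa$ is $\omega$-Erd\H os.
\item[(2)] Every infinite dimensional Banach space of density at least
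$\kappa$ contains a subsymmetric sequence.
\item[(3)] Every uniformly convex Banach space with a
$1$-unconditional basis of cardinality $\kappa$ contains a basic
sequence equivalent to all of its subsequences.
\end{enumerate}
\end{thm}

Hence each of $\mathfrak{ns}$ and $\mathfrak{ns}_{\rm refl}$ exists if
and only if there is an $\omega$-Erd\H os cardinal, and then it equals
the first one. The new implication is (3)$\Rightarrow$(1). It is
derived from the next theorem.

\begin{thm}\label{space}
Let $\kappa$ be an infinite cardinal which is not $\omega$-Erd\H os.
Then there is a Banach space $\xk$ with a $1$-unconditional basis of
cardinality $\kappa$ which has the following properties.
\begin{enumerate}
\item[(i)] It admits an equivalent lattice norm which is uniformly
convex and uniformly smooth. It has cotype $2$ and type $p$ for all
$p<2$.
\item[(ii)] It contains no isomorphic copy of $\ell^2$.
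\item[(iii)] For every $k\in\nn$, each non trivial $k$-spreading model
of $\xk$ generates a space containing an isomorphic copy of $\ell^2$.
\end{enumerate}
\end{thm}

Assertion (iii) relies on the theory of $k$-spreading models of S.A.
Argyros, V. Kanellopoulos and K. Tyros \cite{AKT}. Its central objects,
the plegma families, are arrays of integers defined by conditions on
their columns. For $k\geq2$ no plegma family is infinite. Nevertheless,
Ramsey's theorem for the finite ones suffices to produce a spreading
sequence, and one can prescribe that sequence through a norm which
tests only such families. Our construction has a similar form, with arrays of
ordinals. To disjointly supported vectors $x_1,\ldots,x_n$ we attach
an array whose $i$-th row lists the heaviest coordinates of $x_i$. We
ask only that each column be homogeneous for a fixed coloring which has
no infinite homogeneous set.

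The difficulty is that a spreading model has to be forced on all
disjointly supported sequences, and not only on the basis. In
\cite{BLT} this is done with a sequence of compact families, each
containing long unions of members of the previous one. The restriction
on $\kappa$ comes from the construction of these families. Here a
single family suffices. We cut the array along its diagonal, and we sum
one half by columns and the other half by rows. All the resulting
pieces have small supremum norm, and they are put together by an
operation of Tsirelson type which does not refer to the coloring
(Proposition \ref{columns}).

Several ingredients are borrowed. The family of finite homogeneous
sets is the one used in \cite{LT}. The recursion with the factor $1/2$
goes back to \cite{T} and \cite{FJ}. Admissibility governed by size
rather than by position is in the spirit of the symmetric versions of
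Tsirelson's space (see \cite{CS}). The formula by which we pass to a
superreflexive norm is a Calder\'on product \cite{C} with $\ell^1$.

\subsection*{Notation}
We work in ZFC, and all Banach spaces are real. A cardinal is
identified with the set of smaller ordinals. For a set $I$, the symbols
$[I]^k$, $[I]^{<\infty}$ and $[I]^\infty$ denote its $k$-element, finite
and infinite subsets respectively. If $s$ is a finite set of ordinals
or a subset of $\nn=\{1,2,\ldots\}$, then $s(i)$ is its $i$-th element.

The finitely supported real functions on $I$ form the space
$c_{00}(I)$. Products and inequalities of functions are pointwise. We
write $\chi_F$ for the indicator function of $F$, we set
$\chi_\alpha=\chi_{\{\alpha\}}$, and we put
$\langle u,z\rangle=\sum_\alpha u(\alpha)z(\alpha)$ for $u\in\rr^I$ and
$z\in c_{00}(I)$. A set $A\subseteq[0,1]^I$ is \emph{solid} if
$0\leq v\leq u\in A$ implies $v\in A$. Equivalently, $hu\in A$ for all
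$u\in A$ and $h\in[0,1]^I$. The second form shows that convex hulls and
pointwise closures of solid sets are solid.

\section{Plegma families and homogeneous sets}
This section contains the facts from \cite{AKT} that we need, together
with a lemma connecting plegma families with colorings of $\kappa$.

\subsection{Plegma families and $k$-spreading models}
Let $k\in\nn$ and $L\in[\nn]^\infty$. A sequence $(s_i)_{i=1}^n$ in
$[L]^k$ is a \emph{plegma family} if
\[
s_1(1)<\ldots<s_n(1)<s_1(2)<\ldots<s_n(2)<\ldots<s_1(k)<\ldots<s_n(k).
\]
These families form the set $\plm_n([L]^k)$, and for $n=2$ they are
called plegma pairs. Subfamilies of plegma families are plegma. Since
a plegma family of given length is determined by its union, Ramsey's
theorem takes the following form.

\begin{thm}[{\cite[Section 1]{AKT}}]\label{ramsey}
If $\plm_n([L]^k)$ is partitioned into finitely many pieces, then one
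of them contains $\plm_n([N]^k)$ for some $N\in[L]^\infty$.
\end{thm}

A bounded family $(x_s)_{s\in[L]^k}$ in a Banach space $X$
\emph{generates} a sequence $(e_n)_n$ of a seminormed space as a
\emph{$k$-spreading model} if, for all $n\in\nn$ and
$a_1,\ldots,a_n\in\rr$,
\[
\Big\|\sum_{i=1}^na_ix_{s_i}\Big\|\longrightarrow
\Big\|\sum_{i=1}^na_ie_i\Big\|_*
\quad\text{as } s_1(1)\to\infty,\ \ (s_i)_{i=1}^n\in\plm_n([L]^k).
\]
In \cite{AKT} a rate of convergence is also specified. It can be
arranged by shrinking $L$, so the resulting sequences are the same. For
$k=1$ one obtains the spreading models of A. Brunel and L. Sucheston
(see \cite{BL}). The model is \emph{non trivial} if
$\|e_1-e_2\|_*>0$, and in this case $\|\cdot\|_*$ is a norm on the
linear span of $(e_n)_n$.

Suppose that $X$ has a basis. We call $(x_s)_{s\in[L]^k}$
\emph{plegma disjoint} if every $x_s$ is finitely supported and
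$\supp x_{s_1}\cap\supp x_{s_2}=\emptyset$ for every plegma pair
$(s_1,s_2)$.

\begin{thm}[{\cite[Sections 3 and 5]{AKT}}]\label{akt}
Let $X$ be a Banach space and $k\in\nn$.
\begin{enumerate}
\item[(i)] For every bounded $(x_s)_{s\in[L]^k}$ in $X$ there is
$N\in[L]^\infty$ such that $(x_s)_{s\in[N]^k}$ generates a
$k$-spreading model.
\item[(ii)] If $X$ is reflexive and has a Schauder basis, then every
$k$-spreading model of $X$ is generated by a family
$(x_0+x_s)_{s\in[\nn]^k}$, where $x_0\in X$ and $(x_s)_{s\in[\nn]^k}$ is
plegma disjoint.
\end{enumerate}
\end{thm}

Part (ii) comes from the canonical tree decomposition of \cite{AKT}.
For $k=1$ it is the usual sliding hump argument.

\subsection{Homogeneous sets}
From now on, and until the end of Section \ref{secmodels}, we fix an
infinite cardinal $\kappa$ which is not $\omega$-Erd\H os and a coloring
$c:[\kappa]^{<\infty}\to\{0,1\}$ with no infinite homogeneous set. Sets
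with at most one element are homogeneous, and a set is homogeneous if
and only if all its finite subsets are.

\begin{lem}\label{plegmahom}
Let $k,n\in\nn$, $L\in[\nn]^\infty$ and $\varphi:[L]^k\to\kappa$. Then
there is $N\in[L]^\infty$ such that
$\{\varphi(s_1),\ldots,\varphi(s_n)\}$ is homogeneous for every
$(s_i)_{i=1}^n\in\plm_n([N]^k)$.
\end{lem}
\begin{proof}
Finitely many applications of Theorem \ref{ramsey} give
$N\in[L]^\infty$ with two properties. First, the equality
$\varphi(s_1)=\varphi(s_2)$ holds either for all plegma pairs in $[N]^k$
or for none. Second, for each $m\leq n$ the color
$c(\{\varphi(s_1),\ldots,\varphi(s_m)\})$ is the same for all members of
$\plm_m([N]^k)$.

Let $(s_i)_{i=1}^n\in\plm_n([N]^k)$ and
$H=\{\varphi(s_1),\ldots,\varphi(s_n)\}$. By the first property, either
$H$ is a singleton or the $\varphi(s_i)$ are distinct. In the latter
case each member of $[H]^m$ is the image of a plegma family of length
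$m$. By the second property, $H$ is homogeneous.
\end{proof}

\section{The set of weights}
In this section we define a convex set $W$ of nonnegative functions on
$\kappa$, which will determine the norm of $\xk$. Its two main
properties are Propositions \ref{columns} and \ref{null}. The first
exploits the finite homogeneous sets and the second the absence of
infinite ones.

\subsection{Definition and basic properties}
Define $\Phi:[0,1]\to[0,1]$ and $(w_n)_n$ by
\[
\Phi(0)=0,\qquad \Phi(t)=e^{2-2/t}\quad(0<t\leq1),\qquad
w_n=\frac{2}{2+\ln n}.
\]
The function $\Phi$ is continuous and strictly increasing. It is convex,
since $\Phi''(t)=4(1-t)t^{-4}\Phi(t)$. The sequence $(w_n)_n$ decreases
from $w_1=1$ to zero, and
\begin{equation}\label{phi}
\Phi(w_n)=\frac1n,\qquad \Phi(t/2)\leq\Phi(t)^2.
\end{equation}
For a set $I$ let
\[
D(I)=\Big\{u\in c_{00}(I):\ 0\leq u\leq1,\ \
\sum_{\alpha\in I}\Phi(u(\alpha))\leq1\Big\}.
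\]
This set is convex and solid, and it contains every $\chi_\alpha$. By
(\ref{phi}),
\begin{equation}\label{few}
|\{\alpha:u(\alpha)>w_n\}|<n\qquad\text{for all }u\in D(I),\ n\in\nn.
\end{equation}
In other words, the $n$-th largest value of $u$ is at most $w_n$.

\begin{defn}
A sequence $(u_i)_{i=1}^n$ in $[0,1]^\kappa$ is called admissible if its
terms have pairwise disjoint supports and $\|u_i\|_\infty\leq w_n$ for
all $i$. For $A\subseteq[0,1]^\kappa$ we set
\[
A'=\Big\{\frac12\sum_{i=1}^nu_i:\ n\in\nn,\ (u_i)_{i=1}^n
\text{ is an admissible sequence in }A\Big\}.
\]
We define
\[
W_0=\{u\in D(\kappa):\ \supp u\text{ is homogeneous}\},\qquad
W_{m+1}=\conv(W_m\cup W_m'),
\]
and $W=\bigcup_{m=0}^\infty W_m$.
\end{defn}

\begin{lem}\label{basic}
The set $W$ is convex and solid, and it contains every $\chi_\alpha$.
Moreover, $W=\conv(W_0\cup W')$ and $W\subseteq D(\kappa)$.
\end{lem}
\begin{proof}
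The sets $W_m$ increase, they are convex for $m\geq1$, and by induction
they are solid. Also $\chi_\alpha\in W_0$. A finite sequence in $W$ lies
in some $W_m$, so $W'\subseteq W$. On the other hand, induction gives
$W_m\subseteq\conv(W_0\cup W')$ for all $m$.

For the last assertion it is enough to check that
$D(\kappa)'\subseteq D(\kappa)$. Let $(u_i)_{i=1}^n$ be admissible in
$D(\kappa)$ and $u=\frac12\sum_iu_i$. By (\ref{phi}),
\[
\sum_\alpha\Phi(u(\alpha))\leq\sum_{i=1}^n\sum_\alpha\Phi(u_i(\alpha))^2
\leq\frac1n\sum_{i=1}^n\sum_\alpha\Phi(u_i(\alpha))\leq1.\qedhere
\]
\end{proof}

\subsection{Families with homogeneous columns}
For $u\in W$ we list the support of $u$ as
$\alpha_u(1),\alpha_u(2),\ldots$ so that the values of $u$ are
nonincreasing, ties being resolved by the order of $\kappa$. By
(\ref{few}), $u(\alpha_u(j))\leq w_j$.

\begin{defn}
Let $u_1,\ldots,u_n\in W$ have pairwise disjoint supports. For
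$1\leq j\leq n$, the $j$-th column of $(u_i)_{i=1}^n$ is the set
\[
\{\alpha_{u_i}(j):\ 1\leq i\leq n,\ |\supp u_i|\geq j\}.
\]
We say that $(u_i)_{i=1}^n$ has homogeneous columns if each of these
$n$ sets is homogeneous.
\end{defn}

No condition is imposed on the sizes of the supports, or on sets which
meet more than one column.

\begin{lem}\label{triangle}
Let $g_1,\ldots,g_n\in W$ have pairwise disjoint supports and satisfy
$\|g_j\|_\infty\leq w_j$ for all $j$. Then $\sum_{j=1}^nw_jg_j\in8W$.
\end{lem}
\begin{proof}
For $m\geq0$ let $J_m=\{j\leq n:2^{-m-1}<w_j\leq2^{-m}\}$ and
$v_m=\frac14\sum_{j\in J_m}g_j$. Suppose that $J_m\neq\emptyset$. Since
$|J_m|\leq\max J_m$, every $j\in J_m$ satisfies
\[
\|g_j/2\|_\infty\leq2^{-m-1}<w_{\max J_m}\leq w_{|J_m|}.
\]
Thus $(g_j/2)_{j\in J_m}$ is an admissible sequence in $W$, and so
$v_m\in W$. Now
\[
\frac18\sum_{j=1}^nw_jg_j\leq\sum_{m\geq0}2^{-m-1}v_m.
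\]
The right hand side has finitely many nonzero terms. As $W$ is convex
and solid, both sides belong to $W$.
\end{proof}

\begin{prop}\label{columns}
Let $u_1,\ldots,u_n\in W$ have pairwise disjoint supports and
homogeneous columns. Then for every
$(b_i)_{i=1}^n\in D(\{1,\ldots,n\})$ we have
\[
\sum_{i=1}^nb_iu_i\in16W.
\]
\end{prop}
\begin{proof}
The hypothesis is invariant under permutations of the $u_i$. So we may
assume that $b_1\geq\ldots\geq b_n$, and then $b_i\leq w_i$ by
(\ref{few}). Write $\alpha_{ij}=\alpha_{u_i}(j)$ whenever
$j\leq|\supp u_i|$. For $1\leq i,j\leq n$ set
\[
g_j=\sum_{r\geq j}b_r\chi_{\alpha_{rj}}\qquad\text{and}\qquad
h_i=\sum_{r>i}u_i(\alpha_{ir})\chi_{\alpha_{ir}},
\]
where the terms with an undefined index are omitted.

The function $g_j$ belongs to $D(\kappa)$ and is supported in the $j$-th
column. Hence $g_j\in W_0$, and $\|g_j\|_\infty\leq b_j\leq w_j$. The
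function $h_i$ is a restriction of $u_i$. Hence $h_i\in W$, and
$\|h_i\|_\infty\leq w_i$. Each of the families $(g_j)_j$ and $(h_i)_i$ is
disjointly supported. We claim that
\begin{equation}\label{split}
\sum_{i=1}^nb_iu_i\leq\sum_{j=1}^nw_jg_j+\sum_{i=1}^nw_ih_i.
\end{equation}
Indeed, at the point $\alpha_{ij}$ the left hand side equals
$b_iu_i(\alpha_{ij})$. If $j\leq i$, this is at most
$w_jb_i=w_jg_j(\alpha_{ij})$. If $j>i$, it is at most
$w_ih_i(\alpha_{ij})$. By Lemma \ref{triangle}, both sums on the right
of (\ref{split}) lie in $8W$. The conclusion follows since $W$ is convex
and solid.
\end{proof}

\subsection{The pointwise closure of $W$}
We give $\rr^\kappa$ the product topology. Let $K$ be the closure of $W$
and $G$ the closure of $W_0\cup W'$. Both sets are compact. By Lemma
\ref{basic}, $K$ is solid and it is the closed convex hull of $G$. Notice
also that (\ref{few}) remains valid for $u\in K$.

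\begin{lem}\label{closure}
The following hold.
\begin{enumerate}
\item[(i)] $K'\subseteq K$.
\item[(ii)] Every $g\in G$ is finitely supported or belongs to $K'$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $(u_i)_{i=1}^n$ be admissible in $K$. The continuous map
\[
(v_1,\ldots,v_n)\mapsto\frac12\sum_{i=1}^n\min\{v_i,u_i\}
\]
sends $W^n$ into $W'\subseteq W$. Hence it sends $K^n$ into $K$, and we
evaluate it at $(u_1,\ldots,u_n)$.

(ii) Suppose first that $g$ is in the closure of $W_0$. Each finite
subset of $\supp g$ is contained in the support of a member of $W_0$.
Therefore $\supp g$ is homogeneous, and by the choice of $c$ it is
finite.

Suppose next that $g\neq0$ is the limit of a net
$g^\gamma=\frac12\sum_{i=1}^{n_\gamma}u_i^\gamma$, where each
$(u_i^\gamma)_{i=1}^{n_\gamma}$ is admissible in $W$. Pick $\alpha$ with
$g(\alpha)>0$. Since $g^\gamma(\alpha)\leq w_{n_\gamma}/2$ and
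$w_n\to0$, the net $(n_\gamma)$ is eventually bounded. Passing to a
subnet, we may assume that $n_\gamma=n$ is constant and that
$u_i^\gamma\to u_i\in K$ for each $i\leq n$. The relations
$u_i^\gamma\leq w_n$ and $u_i^\gamma u_j^\gamma=0$, for $i\neq j$, pass to
the limit. Thus $(u_i)_{i=1}^n$ is admissible and
$g=\frac12\sum_iu_i\in K'$.
\end{proof}

The next proof uses representing measures in the manner of Rainwater's
theorem. We need the standard fact that every point in the closed convex
hull of a compact subset $Q$ of a locally convex space is the barycenter
of a Radon probability measure on $Q$ (see \cite[Proposition 1.2]{P}).

\begin{prop}\label{null}
Let $(z_l)_l$ be a sequence of nonnegative, disjointly supported members
of $c_{00}(\kappa)$ such that $\langle u,z_l\rangle\leq1$ for all $u\in W$
and $l\in\nn$. Then for every $\ee>0$ there is
$z\in\conv\{z_l:l\in\nn\}$ with $\langle u,z\rangle<\ee$ for all $u\in W$.
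\end{prop}
\begin{proof}
By continuity, $\langle u,z_l\rangle\leq1$ for all $u\in K$. For
nonnegative $v\in\rr^\kappa$ put
\[
\tau(v)=\limsup_l\,\langle v,z_l\rangle.
\]
As the $z_l$ have disjoint supports, $\tau(v)$ is not affected by changing
finitely many values of $v$. Let $S$ be the set of all finite sums of
disjointly supported members of $K$, and let
$\theta=\sup\{\tau(v):v\in S\}$.

\textbf{Step 1.} We have $\theta\leq2$.

Let $v=\sum_{i=1}^nu_i$, with $u_1,\ldots,u_n\in K$ disjointly supported.
By (\ref{few}) the set $F=\{\alpha:v(\alpha)>w_n\}$ is finite. The sequence
$(u_i\chi_{\kappa\setminus F})_{i=1}^n$ is admissible in $K$. Lemma
\ref{closure}(i) gives $\frac12v\chi_{\kappa\setminus F}\in K$, and so
$\tau(v)\leq2$.

\textbf{Step 2.} We have $\theta\leq\theta/2$.

Let $v=\sum_{i=1}^nu_i$ be as above, let $A_i=\supp u_i$, and consider the
compact set
\[
Q=\Big\{\sum_{i=1}^ng_i\chi_{A_i}:\ g_1,\ldots,g_n\in G\Big\}.
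\]
The sets $A_i$ are disjoint and $K$ is solid. Hence, by Lemma
\ref{closure}(ii), each $f\in Q$ is the sum of a finitely supported
function and a member of $\frac12S$. It follows that
$\tau(f)\leq\theta/2$. Also $0\leq\langle f,z_l\rangle\leq n$ for all $l$.

Each $u_i=u_i\chi_{A_i}$ lies in the closed convex hull of $G$, so $v$ lies
in the closed convex hull of $Q$. Let $\mu$ be a Radon probability measure
on $Q$ with barycenter $v$. By Fatou's lemma for uniformly bounded
functions,
\[
\tau(v)=\limsup_l\int_Q\langle f,z_l\rangle\,d\mu(f)
\leq\int_Q\tau(f)\,d\mu(f)\leq\theta/2.
\]

The two steps give $\theta=0$. So the functions
$u\mapsto\langle u,z_l\rangle$ form a bounded sequence in $C(K)$ which
tends to zero pointwise, and therefore weakly. Mazur's theorem provides
the required convex combination.
\end{proof}

\section{The space $\xk$}
We now turn the sets $W$ and $D(\nn)$ into norms, and we establish
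assertions (i) and (ii) of Theorem \ref{space}.

\subsection{The definition of the spaces $\xk$ and $Y$}
For $x,u\in c_{00}(I)$ with $u\geq0$ we set
\[
q(x,u)=\sum_{\alpha\in I}\frac{x(\alpha)^2}{u(\alpha)},
\]
where $0/0=0$ and $t/0=\infty$ for $t>0$. Let $A\subseteq D(I)$ be a convex
solid set containing every $\chi_\alpha$. Define
\[
\|x\|_A=\inf\{q(x,u)^{1/2}:u\in A\},\qquad x\in c_{00}(I).
\]
This quantity is finite, since $A$ contains the averages of the
$\chi_\alpha$, and it is at least $\|x\|_2$. The identity
$t^2/r=\sup_{b\in\rr}(2bt-b^2r)$ shows that $q$ is jointly convex. Hence
$\|\cdot\|_A^2$ is convex, and being even and $2$-homogeneous it is the
square of a norm. Clearly $\|\chi_\alpha\|_A=1$, and $|x|\leq|y|$ implies
$\|x\|_A\leq\|y\|_A$. Since $q(x,u)$ is additive in $x^2$, we also have
\begin{equation}\label{concave}
\Big\|\Big(\sum_{i=1}^nx_i^2\Big)^{1/2}\Big\|_A^2\geq\sum_{i=1}^n\|x_i\|_A^2
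\qquad\text{for all }x_1,\ldots,x_n\in c_{00}(I).
\end{equation}
In particular, disjointly supported vectors satisfy a lower
$\ell^2$-estimate with constant one.

\begin{defn}
The space $\xk$ is the completion of $c_{00}(\kappa)$ under the norm
$\|\cdot\|=\|\cdot\|_W$. The space $Y$ is the completion of $c_{00}(\nn)$
under the norm $\|\cdot\|_Y=\|\cdot\|_{D(\nn)}$.
\end{defn}

Thus $(\chi_\alpha)_{\alpha<\kappa}$ is a normalized $1$-unconditional basis
of $\xk$, and $\xk$ is a Banach lattice of density $\kappa$. The unit
vectors form a $1$-symmetric basis of $Y$.

\begin{lem}\label{Y}
The space $Y$ contains an isomorphic copy of $\ell^2$.
\end{lem}
\begin{proof}
Let $F\subseteq\nn$ have $n$ elements, let $u\in D(\nn)$ and let $t$ be the
mean of $u$ on $F$. By convexity, $n\Phi(t)\leq1$ and
$q(\chi_F,u)\geq n/t\geq n/w_n$. Equality holds for $u=w_n\chi_F$. Hence
$\|\chi_F\|_Y^2=n/w_n$.

Choose disjoint sets $F_l\subseteq\nn$ with $|F_l|=2^l$ and let
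$y_l=\chi_{F_l}/\|\chi_{F_l}\|_Y$, for $l\in\nn$. Given $r\in\nn$, put
$u=\frac12\sum_{l=1}^rw_{2^l}\chi_{F_l}$. By (\ref{phi}),
\[
\sum_j\Phi(u(j))\leq\sum_{l=1}^r2^l\cdot4^{-l}<1,
\]
so $u\in D(\nn)$. Moreover $q(y_l,u)=2$ for $l\leq r$. Together with
(\ref{concave}) this gives
\[
\sum_{l=1}^ra_l^2\leq\Big\|\sum_{l=1}^ra_ly_l\Big\|_Y^2\leq2\sum_{l=1}^ra_l^2
\]
for all $a_1,\ldots,a_r\in\rr$.
\end{proof}

\subsection{Uniform convexity}
We use the following results on Banach lattices (see
\cite[1.d.8, 1.f.1, 1.f.3 and 1.f.7]{LTz}). A lattice with an upper
$r$-estimate for disjoint vectors is $p$-convex for all $1<p<r$. A lattice
which is $p$-convex and $2$-concave, where $1<p\leq2$, has type $p$ and
cotype $2$, and it has an equivalent lattice norm which is uniformly convex
and uniformly smooth.

\begin{prop}\label{uc}
The space $\xk$ has cotype $2$ and type $p$ for all $p<2$. It admits an
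equivalent lattice norm which is uniformly convex and uniformly smooth. In
particular, it is reflexive.
\end{prop}
\begin{proof}
By (\ref{concave}), $\xk$ is $2$-concave. So it suffices to prove an upper
$r$-estimate for every $1<r<2$, and we may restrict to finitely supported
vectors.

Let $x_1,\ldots,x_n\in c_{00}(\kappa)$ be disjointly supported. If $u_i\in W$
and $\supp u_i\subseteq\supp x_i$, then $(w_nu_i)_{i=1}^n$ is admissible, so
$\frac{w_n}2\sum_iu_i\in W$. Since $W$ is solid, such $u_i$ suffice to
compute $\|x_i\|$. Taking infima we obtain
\begin{equation}\label{log}
\Big\|\sum_{i=1}^nx_i\Big\|^2\leq(2+\ln n)\sum_{i=1}^n\|x_i\|^2.
\end{equation}
Assume now that $\sum_i\|x_i\|^r=1$ and that the norms are arranged in
nonincreasing order. Then $\|x_i\|\leq i^{-1/r}$. Applying (\ref{log}) to
each of the groups $2^m\leq i<2^{m+1}$, we get
\[
\Big\|\sum_{i=1}^nx_i\Big\|\leq\sum_{m=0}^\infty(2+m)^{1/2}\,2^{m/2-m/r}.
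\]
The series converges because $r<2$.
\end{proof}

\subsection{The space $\xk$ does not contain $\ell^2$}
The following is obtained by applying Proposition \ref{null} to the squares
of norming functionals.

\begin{prop}\label{nol2}
No subspace of $\xk$ is isomorphic to $\ell^2$.
\end{prop}
\begin{proof}
Suppose otherwise. A sliding hump argument gives a normalized, disjointly
supported sequence $(x_l)_l$ in $c_{00}(\kappa)$ and $C>0$ such that
$\|\sum_la_lx_l\|\leq C\|a\|_2$ for all $a\in c_{00}(\nn)$. By the
Hahn--Banach theorem and $1$-unconditionality, there are
$f_l\in c_{00}(\kappa)$ such that $\supp f_l\subseteq\supp x_l$,
$\langle f_l,x_l\rangle=1$ and $|\langle f_l,y\rangle|\leq\|y\|$ for all
$y\in c_{00}(\kappa)$. Set $z_l=f_l^2$. For $u\in W$ we have
\[
\langle u,z_l\rangle=\langle f_l,uf_l\rangle\leq\|uf_l\|
\leq q(uf_l,u)^{1/2}=\langle u,z_l\rangle^{1/2}.
\]
Hence $\langle u,z_l\rangle\leq1$, and Proposition \ref{null} applies to
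$(z_l)_l$.

Let $z=\sum_l\lambda_lz_l$ be any convex combination. Put
$x=\sum_l\sqrt{\lambda_l}\,x_l$ and $f=\sum_l\sqrt{\lambda_l}\,f_l$. Then
$f^2=z$, $\langle f,x\rangle=1$ and $\|x\|\leq C$. Choose $u\in W$ with
$q(x,u)\leq2C^2$. By the Cauchy--Schwarz inequality,
\[
1=\langle f,x\rangle^2\leq q(x,u)\,\langle u,f^2\rangle\leq2C^2\langle u,z\rangle.
\]
This contradicts Proposition \ref{null} for $\ee=1/(2C^2)$.
\end{proof}

\section{The $k$-spreading models of $\xk$}\label{secmodels}
In this section we show that plegma disjoint families in $\xk$ generate, up
to equivalence, at most two non trivial spreading sequences. Theorem
\ref{main} requires only the case $k=1$, but the argument is the same for
all $k$.

\subsection{Estimates for disjointly supported vectors}
Let $x\in c_{00}(\kappa)$ with $\|x\|<1$. Since $W$ is solid, there is
$u\in W$ with $\supp u=\supp x$ and $q(x,u)\leq1$. Any such $u$ will be
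called a \emph{weight for} $x$.

\begin{lem}\label{estimates}
Let $x_1,\ldots,x_n\in c_{00}(\kappa)$ be disjointly supported with
$\|x_i\|<1$, and let $u_i$ be a weight for $x_i$. Let
$a=(a_i)_{i=1}^n\in\rr^n$ and $x=\sum_{i=1}^na_ix_i$. Then the following
hold.
\begin{enumerate}
\item[(i)] $\|x\|\leq\sqrt2\,\|a\|_2+n\|a\|_1\max_i\|x_i\|_\infty$.
\item[(ii)] $\|x\|\geq\|a\|_Y\min_i\|x_i\|_\infty$.
\item[(iii)] If $(u_i)_{i=1}^n$ has homogeneous columns, then
$\|x\|\leq4\|a\|_Y$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $F_i=\{\alpha:u_i(\alpha)>w_n\}$ and $F=\bigcup_iF_i$. By (\ref{few}),
$|F_i|<n$, and therefore $\|x\chi_F\|\leq n\|a\|_1\max_i\|x_i\|_\infty$. The
sequence $(u_i\chi_{\kappa\setminus F})_{i=1}^n$ is admissible, so
$u=\frac12\sum_iu_i\chi_{\kappa\setminus F}$ belongs to $W$. Hence
\[
\|x\chi_{\kappa\setminus F}\|^2\leq q(x\chi_{\kappa\setminus F},u)
\leq2\sum_{i=1}^na_i^2\,q(x_i,u_i)\leq2\|a\|_2^2.
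\]

(ii) We may assume that $\eta=\min_i\|x_i\|_\infty>0$. Pick $\beta_i$ with
$|x_i(\beta_i)|\geq\eta$. These points are distinct. Since
$W\subseteq D(\kappa)$,
\[
\|x\|\geq\|x\|_{D(\kappa)}\geq\eta\Big\|\sum_{i=1}^na_i\chi_{\beta_i}\Big\|_{D(\kappa)}
=\eta\|a\|_Y.
\]

(iii) Let $b\in D(\{1,\ldots,n\})$ with $q(a,b)<\infty$. By Proposition
\ref{columns}, the function $u=\frac1{16}\sum_ib_iu_i$ belongs to $W$. Thus
\[
\|x\|^2\leq q(x,u)=16\sum_{i=1}^n\frac{a_i^2}{b_i}\,q(x_i,u_i)\leq16\,q(a,b).
\]
It remains to take the infimum over $b$.
\end{proof}

\subsection{The classification}
\begin{thm}\label{models}
Let $k\in\nn$ and let $(x_s)_{s\in[L]^k}$ be a plegma disjoint family in
$\xk$ which generates a non trivial $k$-spreading model $(e_n)_n$. Then
$(e_n)_n$ is equivalent to the unit vector basis of $\ell^2$ or of $Y$.
\end{thm}
\begin{proof}
After scaling, we may assume that $\|x_s\|<1$ for all $s$. We fix a weight
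$u_s$ for each $x_s$. Note that $(x_s)_{s\in[N]^k}$ generates $(e_n)_n$ for
every $N\in[L]^\infty$. We distinguish two cases.

\textbf{Case 1.} For every $\eta>0$ there is $N\in[L]^\infty$ such that
$\|x_s\|_\infty\leq\eta$ for all $s\in[N]^k$.

Fix $n\in\nn$ and $a\in\rr^n$. We apply (\ref{concave}) and Lemma
\ref{estimates}(i) along the plegma families in $[N]^k$, and then we let
$\eta\to0$. This yields
\[
\|e_1\|_*\,\|a\|_2\leq\Big\|\sum_{i=1}^na_ie_i\Big\|_*\leq\sqrt2\,\|a\|_2.
\]
Since the model is non trivial, $\|e_1\|_*>0$. So $(e_n)_n$ is equivalent to
the basis of $\ell^2$.

\textbf{Case 2.} The assumption of Case 1 fails.

By Ramsey's theorem there are $\eta>0$ and $N\in[L]^\infty$ such that
$\|x_s\|_\infty>\eta$ for all $s\in[N]^k$. Fix $n\in\nn$ and $a\in\rr^n$. For
$1\leq j\leq n$ define $\varphi_j:[N]^k\to\kappa$ by
$\varphi_j(s)=\alpha_{u_s}(j)$ if $|\supp u_s|\geq j$, and $\varphi_j(s)=0$
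otherwise. We apply Lemma \ref{plegmahom} successively to
$\varphi_1,\ldots,\varphi_n$. We obtain $N'\in[N]^\infty$ such that, for every
$(s_i)_{i=1}^n\in\plm_n([N']^k)$ and $j\leq n$, the set
$\{\varphi_j(s_i):i\leq n\}$ is homogeneous. This set contains the $j$-th
column of $(u_{s_i})_{i=1}^n$. Hence parts (ii) and (iii) of Lemma
\ref{estimates} apply to all these plegma families, and in the limit
\[
\eta\,\|a\|_Y\leq\Big\|\sum_{i=1}^na_ie_i\Big\|_*\leq4\,\|a\|_Y.
\]
The constants do not depend on $n$ or $a$, so $(e_n)_n$ is equivalent to the
basis of $Y$.
\end{proof}

\begin{cor}\label{alll2}
Let $k\in\nn$ and let $(e_n)_n$ be a non trivial $k$-spreading model of
$\xk$. Then $(e_{2n}-e_{2n-1})_n$ is equivalent to the unit vector basis of
$\ell^2$ or of $Y$. In particular, the space generated by $(e_n)_n$ contains
an isomorphic copy of $\ell^2$.
\end{cor}
\begin{proof}
A family generating $(e_n)_n$ lies in the closed span of countably many of
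the $\chi_\alpha$. This subspace has a Schauder basis, and it is reflexive by
Proposition \ref{uc}. By Theorem \ref{akt}, we may assume that $(e_n)_n$ is
generated by $(x_0+x_s)_{s\in[L]^k}$, where $(x_s)_{s\in[L]^k}$ is plegma
disjoint and generates a $k$-spreading model $(e'_n)_n$.

The vector $x_0$ cancels from every linear combination whose coefficients
add up to zero. Therefore $(e_{2n}-e_{2n-1})_n$ and $(e'_{2n}-e'_{2n-1})_n$
are isometrically equivalent. In particular $(e'_n)_n$ is non trivial, and
Theorem \ref{models} applies to it. The bases of $\ell^2$ and $Y$ are
symmetric, so each of them is equivalent to the corresponding sequence of
differences. This proves the first assertion, and the second follows from
Lemma \ref{Y}.
\end{proof}

Propositions \ref{uc} and \ref{nol2} and Corollary \ref{alll2} complete the
proof of Theorem \ref{space}.

\section{Subsymmetric sequences and $\omega$-Erd\H os cardinals}
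It remains to pass from the spreading models of $\xk$ to the sequences
which lie in it, and to assemble the proof of Theorem \ref{main}.

\begin{thm}\label{nosub}
Let $\kappa$ be an infinite cardinal which is not $\omega$-Erd\H os. Then no
basic sequence in $\xk$ is equivalent to all of its subsequences.
\end{thm}
\begin{proof}
Assume that $(x_n)_n$ is such a sequence. For $C\in\nn$ let $\mathcal A_C$
consist of all $L\in[\nn]^\infty$ such that
\[
\frac1C\Big\|\sum_ia_ix_i\Big\|\leq\Big\|\sum_ia_ix_{L(i)}\Big\|
\leq C\Big\|\sum_ia_ix_i\Big\|\qquad\text{for all }a\in c_{00}(\nn).
\]
These sets are closed and cover the Polish space $[\nn]^\infty$. By Baire's
theorem there are $C,m\in\nn$ and $t\in[\nn]^m$ such that $\mathcal A_C$
contains every $L$ having $t$ as an initial segment. Consequently, whenever
$\max t<l_1<\ldots<l_n$, the sequence $(x_{l_i})_{i=1}^n$ is equivalent to
$(x_{m+i})_{i=1}^n$ with the constants $1/C$ and $C$.

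It follows that $(x_n)_n$ is bounded. Hence one of its subsequences generates
a spreading model, and this model is equivalent to $(x_{m+i})_i$. In
particular it is non trivial. By Corollary \ref{alll2}, the closed span of
$(x_{m+i})_i$ contains $\ell^2$. This contradicts Proposition \ref{nol2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The implication (2)$\Rightarrow$(3) is immediate. If (1) fails, then $\xk$,
equipped with the uniformly convex lattice norm of Proposition \ref{uc},
violates (3) by Theorem \ref{nosub}.

The implication (1)$\Rightarrow$(2) is Ketonen's theorem \cite{Ke}, and we
recall the argument for completeness. Let $\kappa$ be $\omega$-Erd\H os. Then
$\kappa$ is uncountable, since the coloring of the nonempty finite subsets of
$\nn$ according to whether $|s|\leq\min s$ has no infinite homogeneous set.
Let $X$ have density at least $\kappa$. By Riesz's lemma and transfinite
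induction, there are unit vectors $(x_\alpha)_{\alpha<\kappa}$ in $X$ at mutual
distances at least $1/2$.

Let $((a^i,r_i))_i$ enumerate the pairs consisting of a finite rational
sequence $a^i=(a^i_j)_{j=1}^{m_i}$ and a rational number $r_i$. Choose
integers $n_1<n_2<\ldots$ with $n_i\geq m_i$. For $s\in[\kappa]^{n_i}$ set
$c(s)=1$ if
\[
\Big\|\sum_{j=1}^{m_i}a^i_jx_{s(j)}\Big\|<r_i,
\]
and let $c(s)=0$ in all other cases. Let $H=\{\alpha_1<\alpha_2<\ldots\}$ be a
homogeneous set of order type $\omega$. Each member of $[H]^{m_i}$ is an
initial segment of a member of $[H]^{n_i}$. Hence the above inequality holds
either for all $s\in[H]^{m_i}$ or for none. It follows that
$(x_{\alpha_n})_n$ is isometrically equivalent to all its subsequences. It is
not constant, so by a theorem of Brunel and Sucheston (see \cite{BL}) the
sequence $(x_{\alpha_{2n}}-x_{\alpha_{2n-1}})_n$ is an unconditional basic
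sequence. It is therefore subsymmetric.
\end{proof}

\begin{rem}
The absence of infinite homogeneous sets enters the construction only in
Lemma \ref{closure}(ii), and through it in Proposition \ref{nol2}. Assertions
(i) and (iii) of Theorem \ref{space} hold for every coloring. If $H$ is a
countably infinite homogeneous set, then $(\chi_\alpha)_{\alpha\in H}$ is
isometrically equivalent to the basis of $Y$. Thus, for an arbitrary coloring
of an infinite cardinal, the associated space contains a subsymmetric sequence
if and only if the coloring has an infinite homogeneous set.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AKT} S.A. Argyros, V. Kanellopoulos and K. Tyros,
\emph{Finite order spreading models}, Adv. Math. 234 (2013), 574--617.
Section numbers refer to the arXiv version of May 2011.

\bibitem{AM} S.A. Argyros and P. Motakis, \emph{$\alpha$-large families and
applications to Banach space theory}, Topology Appl. 172 (2014), 47--67.

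\bibitem{BL} B. Beauzamy and J.-T. Laprest\'e, \emph{Mod\`eles \'etal\'es des
espaces de Banach}, Travaux en Cours, Hermann, Paris, 1984.

\bibitem{BLT} C. Brech, J. Lopez-Abad and S. Todorcevic, \emph{Homogeneous
families on trees and subsymmetric basic sequences}, Adv. Math. 334 (2018),
322--388.

\bibitem{C} A.P. Calder\'on, \emph{Intermediate spaces and interpolation, the
complex method}, Studia Math. 24 (1964), 113--190.

\bibitem{CS} P.G. Casazza and T.J. Shura, \emph{Tsirelson's space}, Lecture
Notes in Math. 1363, Springer, 1989.

\bibitem{DLT} P. Dodos, J. Lopez-Abad and S. Todorcevic, \emph{Banach spaces
and Ramsey theory: some open problems}, Rev. R. Acad. Cienc. Exactas F\'is.
Nat. Ser. A Mat. 104 (2010), 435--450; arXiv:1006.2668.

\bibitem{FJ} T. Figiel and W.B. Johnson, \emph{A uniformly convex Banach space
which contains no $\ell_p$}, Compositio Math. 29 (1974), 179--190.

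\bibitem{Ka} A. Kanamori, \emph{The higher infinite}, second edition,
Springer, 2003.

\bibitem{Ke} J. Ketonen, \emph{Banach spaces and large cardinals}, Fund. Math.
81 (1974), 291--303.

\bibitem{LTz} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces
II: Function spaces}, Springer, 1979.

\bibitem{L} J. Lopez-Abad, \emph{Some problems concerning basic sequences in
Banach spaces}, Extracta Math. 26 (2011), 295--316.

\bibitem{LT} J. Lopez-Abad and S. Todorcevic, \emph{Positional graphs and
conditional structure of weakly null sequences}, Adv. Math. 242 (2013),
163--186.

\bibitem{O} E. Odell, \emph{A nonseparable Banach space not containing a
subsymmetric basic sequence}, Israel J. Math. 52 (1985), 97--109.

\bibitem{P} R.R. Phelps, \emph{Lectures on Choquet's theorem}, second edition,
Lecture Notes in Math. 1757, Springer, 2001.

\bibitem{T} B.S. Tsirelson, \emph{Not every Banach space contains an imbedding
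of $\ell_p$ or $c_0$}, Funct. Anal. Appl. 8 (1974), 138--141.

\end{thebibliography}

\end{document}
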